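\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\cre}{\mathsf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Mab}{Mab}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Neg}{Neg}
\DeclareMathOperator{\ex}{ex}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
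\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{$K$-semistability is not an open condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 8$ we construct a $K$-stable polarized manifold with
ample canonical bundle which has arbitrarily small $K$-unstable deformations.
Thus $K$-semistability and $K$-stability are not open in families, either in
the Zariski or in the Euclidean topology, and they are not constructible. As an
application, $K$-semistability in a bounded family cannot be checked on test
configurations of bounded exponent, and Donaldson's lower bound for the Calabi
energy can take infinitely many values on such a family.
\end{abstract}

\maketitle

\section{Introduction}

$K$-stability was introduced by Tian \cite{Ti} and Donaldson \cite{Do1} in order
to decide which polarized manifolds carry a K\"ahler metric of constant scalar
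curvature (cscK). Being modelled on Geometric Invariant Theory, it is also
expected to select the varieties which form a moduli space. For both purposes
one meets the same difficulty: the definition involves all degenerations of the
manifold, with no restriction on their singularities or on the size of the
projective embedding in which they take place. We start by fixing the
terminology.

\begin{defn}
Let $(X,L)$ be a polarized complex manifold.
\begin{enumerate}
\item A \emph{test configuration} is a flat $\CC^*$-equivariant family
$(\cX,\cL)\to\CC$, with $\cL$ a relatively ample $\QQ$-line bundle, whose fibre
over $1$ is $(X,L)$. It has \emph{exponent} $r$ if it is induced by a
one-parameter subgroup of $GL(H^0(X,rL))$.
\item $(X,L)$ is \emph{$K$-semistable} if the Donaldson--Futaki invariant
$\DF(\cX,\cL)$ is always non-negative, and \emph{$K$-unstable} otherwise. (Our
sign is that of \cite{BHJ}, opposite to that of \cite{ADL}.)
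\item $(X,L)$ is \emph{$K$-stable} if $\DF(\cX,\cL)>0$ for every non-trivial
normal test configuration.
\end{enumerate}
\end{defn}

Arezzo, Della Vedova and La Nave \cite{ADL} dealt with the singularities. By
extending the Futaki invariant to big and nef bundles, they proved that smooth
test configurations with reduced normal crossing central fibre suffice to check
$K$-semistability. For Fano varieties Li and Xu \cite{LX} made the central
fibre irreducible, and later the size of the relevant degenerations was
controlled as well. This gave the theorem of Blum--Liu--Xu \cite{BLX} and Xu
\cite{Xu} that $K$-semistability of Fano varieties is Zariski open, on which
the construction of their moduli rests.

For arbitrary polarizations, openness is the first step of the $K$-moduli
conjecture (see Odaka \cite{Od}, and also Donaldson \cite{Do3}). The known
results point in its favour. In families with finite automorphism groups the
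cscK locus is open in the Euclidean topology \cite{FS}, and Dervan \cite{De},
using Trusiani's solution of the uniform Yau--Tian--Donaldson conjecture
\cite{Tr}, showed that it is a countable intersection of Zariski open sets.
Our main result is that openness of $K$-semistability is nevertheless false.

\begin{thm}\label{thm:main}
For every $n\geq 8$ there are a Zariski open neighbourhood $U$ of $0\in\CC$ and
a smooth projective family $(X_t,L_t)_{t\in U}$ of polarized $n$-folds with
ample canonical bundle such that:
\begin{enumerate}
\item $(X_t,L_t)$ is $K$-stable for $t=0$, and for all but countably many $t$;
\item $(X_t,L_t)$ is $K$-unstable along a sequence $t_j\to 0$.
\end{enumerate}
\end{thm}

In particular neither the $K$-semistable nor the $K$-stable manifolds form an
open substack, algebraic or analytic, of the stack of polarized manifolds. We
do not know what happens for $2\le n\le 7$.

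The theorem follows from two independent statements. The first converts
nefness on a surface into $K$-stability.

\begin{thm}\label{thm:nef}
Let $(S_t)_{t\in U}$ be a smooth projective family of surfaces over a smooth
variety, and let $0\in U$. Let $N$ be a real linear combination of two line
bundles on the total space, one of which is relatively ample. Suppose that on
$S_0$ the class $N$ is nef, has $N^2=0$, and is not proportional to a rational
class. Then for every $n\geq8$, after shrinking $U$ to a Zariski neighbourhood
of $0$, there is a smooth projective family $(X_t,L_t)_{t\in U}$ of polarized
$n$-folds with ample canonical bundle satisfying the following alternative:
\begin{enumerate}
\item either $N$ is nef on $S_t$, and $(X_t,L_t)$ is $K$-stable,
\item or $N$ is not nef on $S_t$, and $(X_t,L_t)$ is $K$-unstable.
\end{enumerate}
\end{thm}

Lesieutre \cite{Le} discovered, using eigenvectors of the Cremona action, that
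nefness of real classes is not Zariski open. Our second statement sharpens his
example: the class is only quadratic over $\QQ$, and openness fails in the
Euclidean topology too. We use the standard basis of the Picard group.

\begin{thm}\label{thm:cremona}
There is a family $(S_t)$ of blow-ups of $\PP^2$ at ten points, over a Zariski
neighbourhood of $0\in\CC$, on which
$A=9H-3(E_1+\dots+E_8)-2E_9-E_{10}$ is ample, and such that
$N=A+\sqrt2\,(E_1-E_2)$ is nef for $t=0$ and for all but countably many $t$,
but is not nef along a sequence $t_j\to0$.
\end{thm}

By \cite{ADL}, each unstable fibre in Theorem \ref{thm:main} is destabilized by
a test configuration with mild singularities. It turns out that the size of
these configurations cannot be bounded. Let $\Psi(X,L)$ be the supremum of
$-\DF(\cX,\cL)/\|\cX,\cL\|_2$, which is Donaldson's lower bound for the Calabi
energy \cite{Do2}.

\begin{thm}\label{thm:unbounded}
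In the family of Theorem \ref{thm:main}:
\begin{enumerate}
\item for each $r$, only finitely many fibres are destabilized by test
configurations of exponent $r$;
\item the numbers $\Psi(X_{t_j},L_{t_j})$ are positive and tend to zero. In
particular $\Psi$ takes infinitely many values on $U$.
\end{enumerate}
\end{thm}

Let us describe the idea of Theorem \ref{thm:nef}. We build $X$ with a divisor
$D$ whose deformation to the normal cone \cite{RT} has positive Futaki invariant
up to the Seshadri constant $c$ of $D$, and zero invariant at $c$. The number
$c$ is irrational, and $L-cD$ is nef exactly when $N$ is. When $N$ fails to be
nef, the Zariski decomposition lowers the invariant and makes it negative. The
main difficulty is to show that in the nef case \emph{no} test configuration
does better. Since $L-cD$ is degenerate along a submanifold, this requires an
inequality of Hardy type (Proposition \ref{prop:hardy}), which we obtain by
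differentiating sections.

Several ingredients come from earlier work. Irrational double roots of the
Futaki polynomial appear in \cite{ACGT}, and in J.~Liu's counterexample
\cite{Li} to the Yau--Tian--Donaldson conjecture; see also Tian--Zhang
\cite{TZ}. (Our $(X_0,L_0)$ has no cscK metric either, by \cite{FS,Do2}.)
Passing from cones of divisors to volumes on a projective bundle is Cutkosky's
method \cite{Cu}, which Pan and Shen \cite{PS} combined with Lesieutre's
example. The use of the $J$-functional goes back to Chen \cite{Ch} and Weinkove
\cite{We}, ramified covers are used for the cscK problem in \cite{ADS}, and
perturbations of a test configuration by its log discrepancies occur in
Darvas--Zhang \cite{DZ}.

Section 2 collects the tools, Section 3 constructs $(X,L)$, and Section 4
decides its stability. The four theorems above are proved in Section 5.

\section{Extension of the weights of a test configuration to filtrations}

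We shall cut test configurations into pieces, and the pieces need not be
finitely generated. In this section we extend to them the intersection numbers
which make up the Futaki invariant. We omit pull-backs from the notation, write
$A\le A'$ when $A'-A$ is nef, and take the degree $r$ sufficiently divisible.

\begin{defn}
Let $W$ be a projective manifold of dimension $d$, and $M$ an ample $\QQ$-line
bundle. A \emph{filtration} of $(W,M)$ is a real function $\cF$ on the non-zero
elements of the spaces $H^0(W,rM)$ such that the sets $\{\cF\ge i\}\cup\{0\}$ are
subspaces, $\cF(ss')\ge\cF(s)+\cF(s')$, and $\cF(s)/r$ is bounded. Its
\emph{weights} in degree $r$ are its values on a basis adapted to these
subspaces. We set
\[
w(\cF)=\lim_{r} r^{-d-1}\sum(\text{weights in degree }r),\qquad
\max\cF=\sup \cF(s)/r .
\]
We write $\cF+c$ for $s\mapsto\cF(s)+cr$, and $\cF|_T$ for the quotient
filtration on a submanifold $T$.
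\end{defn}

Fix a flag on $W$, or on a blow-up of $W$, with valuation $\val$. By
\cite{BC,WN} there is a bounded concave function $\hat\cF$ on the interior of
the Okounkov body, given at rational points by
\begin{equation}\label{eq:concave}
\hat\cF(\alpha)=\sup\{\cF(s)/r \mid s\in H^0(W,rM),\ \val(s)=r\alpha\},
\end{equation}
whose distribution is the limit distribution of the weights divided by $r$.
In particular $w(\cF)=\int\hat\cF$ and $\max\cF=\sup\hat\cF$.

As in \cite{Sz}, let $\cF[j]$ be the filtration generated by $\lfloor\cF\rfloor$
in degree $j!$. It comes from a test configuration, which we compactify over
$\PP^1$; let $\cM_j$ be its polarization, pulled back to a model dominating
$W\times\PP^1$. By \eqref{eq:concave} and bounded convergence,
$w(\cF)=\lim_j\cM_j^{d+1}/(d+1)!$. For a real divisor class $A$ on $W$ we define
\[
w^A(\cF)=\lim_j A\cdot\cM_j^d/d! .
\]

\begin{prop}\label{prop:weights}
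This limit exists and is linear in $A$. Moreover:
\begin{enumerate}
\item if $T$ is a very general member of a free system $|A|$ and is connected,
then $w^A(\cF)=w(\cF|_T)$;
\item replacing $\cF$ by $\cF+c$ adds $cM^d/d!$ to $w$, and
$cA\cdot M^{d-1}/(d-1)!$ to $w^A$;
\item if $\max\cF\le0$ and $A$ is nef, then $w(\cF)\le0$ and $w^A(\cF)\le0$;
\item if $\max\cF=0$, then $w^M(\cF)\ge(d-1/d)\,w(\cF)$; if $\max\cF\le0$, then
$w^M(\cF)\ge d\,w(\cF)$;
\item if $A\le M$ is ample and $dA\cdot M^{d-1}=(d-1)M^d$, then
$w^A(\cF)\ge(d-1)\,w(\cF)$;
\item if $A$ is free and $\cF'$ is a filtration of $(W,M+\eps A)$ with
$\cF'(ss')\ge\cF(s)$ for $s\in H^0(rM)$ and $s'\in H^0(r\eps A)$, then
$w(\cF')\ge w(\cF)+\eps w^A(\cF)-O(\eps^2)$, with an error independent of $\cF'$.
\end{enumerate}
\end{prop}

\begin{proof}
For $T$ as in (1), the pull-back of $T\times\PP^1$ has no vertical components on
any of the countably many models. So
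$A\cdot\cM_j^d/d!=w(\cF[j]|_T)=w((\cF|_T)[j])$, which tends to $w(\cF|_T)$. This
gives (1), and by linearity the existence of the limit. Assertions (2) and (3)
follow.

It is enough to prove (4) and (5) for test configurations. The first inequality
in (4) is the inequality $I-J\ge J/d$ of \cite[Proposition 7.8]{BHJ}, and the
second follows from it and (2). For (5) we recall Weinkove's theorem \cite{We}:
if $A'$ is ample, $c=dA'\cdot M^{d-1}/M^d$, and $cM-(d-1)A'$ is ample, then the
$J$-equation has a solution. The $J$-functional is then bounded below
\cite{Ch}, so its slope $w^{A'}-cw$ along any test configuration is non-negative
\cite{LS,DK}. We apply this to $A'=A+\eps M$, for which
$cM-(d-1)A'=(d-1)(M-A)+\eps M$, and let $\eps\to0$.

In (6) the flag ideal of $\cF'[j]$ contains that of $\cF[j]$. Hence
$w(\cF')\ge(\cM_j+\eps A)^{d+1}/(d+1)!$, and the coefficients of this polynomial
in $\eps$ are bounded independently of $j$.
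\end{proof}

Next let $E$ be a smooth connected divisor of $W$, or the exceptional divisor of
the blow-up of a connected submanifold. Suppose that $M-xE$ is ample for
$0<x\le\delta$, with $\delta$ rational. Restricting $\cF$ to the sections which
vanish to order at least $rx$ along $E$, we get for rational $x$ a filtration
$\cF^{\ge x}$ of $M-xE$. We call $\cF_x=\cF^{\ge x}|_E$ the \emph{slice} of $\cF$
at $x$.

\begin{prop}\label{prop:slices}
The function $w(\cF_x)$ extends to a bounded continuous function on $(0,\delta)$,
the function $\max\cF_x$ extends to a bounded concave one, and
\[
w(\cF)=w(\cF^{\ge\delta})+\int_0^\delta w(\cF_x)\,dx .
\]
Let $|A|$ be a free system on $W$ whose general member $T$ is connected and has
connected intersection with $E$. If $g$ is continuous and integrable, and
$g(x)\le w^A(\cF_x)$ for rational $x$, then
\[
w^A(\cF)\ge w^A(\cF^{\ge\delta})+\int_0^\delta g(x)\,dx .
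\]
\end{prop}

\begin{proof}
Take a flag starting with $E$. The Okounkov bodies of $M-\delta E$ and of
$(M-xE)|_E$ are the parts $\{\alpha_1\ge\delta\}$ and $\{\alpha_1=x\}$ of the body
of $M$ \cite[\S4]{LM}. By \eqref{eq:concave}, the corresponding concave functions
are the restrictions of $\hat\cF$. This proves the first assertions.

Now apply them to $\cF|_T$, with $T$ very general. A section vanishing to order
$rx$ along $E$ restricts to one vanishing to order $rx$ along $T\cap E$. Hence
$(\cF|_T)^{\ge\delta}\ge\cF^{\ge\delta}|_T$ and $(\cF|_T)_x\ge\cF_x|_{T\cap E}$,
and we conclude by Proposition \ref{prop:weights}(1).
\end{proof}

Consider now a normal test configuration of an $n$-dimensional $(X,L)$. We
compactify it and pull it back to a smooth model $(\cX,\cL)$ dominating
$X\times\PP^1$. Write $\cX_0=\sum n_j\cE_j$ and $\cL=L+\sum n_j\varphi_j\cE_j$.
Let $v_j$ be the valuation of $X$ induced by $n_j^{-1}\ord_{\cE_j}$, and put
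$\sigma_j=n_j\cE_j\cdot\cL^n/n!\ge0$. The associated filtration is
\begin{equation}\label{eq:filtration}
\cF(s)=\min_j\,(v_j(s)+r\varphi_j).
\end{equation}
Let $\mu=nK_X\cdot L^{n-1}/L^n$ and
$K^{\log}=K_{\cX/\PP^1}+\cX_{0,\rm red}-\cX_0$, and denote log discrepancies by
$A_X$. The non-Archimedean Mabuchi functional is
\begin{equation}\label{eq:mab}
\Mab(\cX,\cL)=\frac{K^{\log}\cdot\cL^n}{n!}-\mu\frac{\cL^{n+1}}{(n+1)!}
=\sum_j\sigma_jA_X(v_j)+w^{K_X}(\cF)-\mu\,w(\cF).
\end{equation}
Up to a positive normalizing factor one has $\Mab\le\DF$, with equality when the
central fibre is reduced. Moreover $\Mab$ is homogeneous under normalized base
change, so $K$-semistability is equivalent to $\Mab\ge0$
\cite[\S\S7--8]{BHJ}.

\begin{prop}\label{prop:bfj}
Let $D\subset X$ be a smooth prime divisor, let $c\ge0$ be rational with $L-cD$
ample, and put $\cG=\cF^{\ge c}$.
\begin{enumerate}
\item For every smooth prime divisor $\Sigma$ we have
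$w^\Sigma(\cG)\le w(\cG|_\Sigma)+\sum\sigma_jv_j(\Sigma)$.
\item Let $\Delta$ be a nef divisor and let $a_j\ge0$. Define $\cG^\eps$, on the
sections of $r(L+\eps\Delta)$ vanishing to order at least $rc$ along $D$, by
\eqref{eq:filtration} with $\varphi_j+\eps a_j$ in place of $\varphi_j$. Then, as
$\eps\downarrow0$,
\[
w(\cG^\eps)\le w(\cG)+\eps\Big(\sum\sigma_ja_j+w^\Delta(\cG)\Big)+o(\eps).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Both statements are unchanged by adding a constant to all $\varphi_j$, so we may
assume $\varphi_j>0$. Let $\cD$ be the strict transform of $D\times\PP^1$ and
$\cL_c=\cL-c\cD$. If $\tau$ is the coordinate of $\PP^1$, the sections of
$r\cL_c$ are spanned by the $\tau^{-i}s$ with $0\le i\le\cG(s)$. Hence $\cL_c$ is
big, its volume is $(n+1)!\,w(\cG)$, and its restricted volume along the strict
transform of $\Sigma\times\PP^1$ is $n!\,w(\cG|_\Sigma)$.

By \cite[Theorems A and B]{BFJ}, the volume is $C^1$ on the big cone with
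differential $(n+1)\langle\cL_c^n\rangle$, and the value of
$\langle\cL_c^n\rangle$ on a prime divisor is the restricted volume along it.
Proposition \ref{prop:weights}(1) then gives
$n!\,w^A(\cG)=\langle\cL_c^n\rangle\cdot A$ for all $A$. Since $\cD$ does not
contain $\cE_j$, we also get
$\langle\cL_c^n\rangle\cdot\cE_j\le\cL^n\cdot\cE_j$. Now (1) follows because the
pull-back of $\Sigma\times\PP^1$ is its strict transform plus
$\sum n_jv_j(\Sigma)\cE_j$. For (2), differentiate the volume in the direction
$\Delta+\sum n_ja_j\cE_j$.
\end{proof}

Finally, log discrepancies measure the loss caused by a derivative.

\begin{lem}\label{lem:derivative}
Let $D$ be a reduced simple normal crossing divisor on $W$, and $v$ a divisorial
valuation. Let $\zeta$ be a vector field which is regular and tangent to $D$
near the generic point of the centre of $v$. Then
$v(\zeta f)\ge v(f)-A_{(W,D)}(v)$ for every rational function $f$.
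\end{lem}

\begin{proof}
We may assume $v=\ord_F$, with $F=\{u=0\}$ on a smooth model $W'$. At the generic
point of $F$, the determinant of $T_{W'}(-\log F)\to T_W(-\log D)$ vanishes to
order $a=A_{(W,D)}(v)$. By Cramer's rule $u^a\zeta$ is regular and tangent to $F$
there, so it does not decrease $\ord_F$.
\end{proof}

\section{Construction of a polarized manifold from an irrational nef class}

Let $S$ be a smooth projective surface, with line bundles $\Gamma$, $\Gamma'$
spanning a real plane $\Pi$, and with $\Gamma$ ample. Let $N\in\Pi$ be nef, with
$N^2=0$, and not proportional to a rational class. Fix $n\ge8$ and put $k=n-4$.

We replace $\Gamma$ by a very ample multiple, without higher cohomology, such
that $\Gamma-2K_S$ is ample and $h^0(\Gamma)>k$. We then fix a closed fundamental
parallelogram $\Pi_0$ for the lattice generated by $\Gamma,\Gamma'$, and a number
$\theta$, such that
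\begin{equation}\label{eq:theta}
e_S-8\Gamma\ \text{ and }\ \theta\Gamma-e_S\ \text{ are ample for all }e_S\in\Pi_0 .
\end{equation}
The class $N$ is positive on every curve $R$, since otherwise it would span the
rational line $R^\perp\cap\Pi$. So on the universal curve
$I\subset S\times|\Gamma|$ it is nef, and relatively ample over $|\Gamma|$. If $h$
is the hyperplane class of $|\Gamma|$, it follows that $N+h$ is ample on $I$.
Thus for some $C_0>0$
\begin{equation}\label{eq:incidence}
C_0(N+h)-\Gamma\ \text{ is ample on } I .
\end{equation}

We shall also choose a rational class $\Theta\in\Pi$ such that, after rescaling
$N$,
\[
\Theta=N+z_0\Gamma,\qquad (\Theta-u\Gamma)^2=\Gamma^2\,Q(u),\qquad
Q(u)=(u-z_0)(u-z_1),
\]
with $0<z_0<z_1$. The polynomial $Q\in\QQ[u]$ is irreducible. Since
$z_1-z_0=2N\cdot\Gamma/\Gamma^2$ and rational classes are dense in $\Pi$, the pair
$(z_0,z_1)$ can be taken as close to $(0,1)$ as we wish.

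The construction depends on a large integer $\nu$, and we put
\[
\lambda=\nu^4,\qquad \Lambda=\nu^3 .
\]
Let $\mathbb E$ be an elliptic curve and $B=S\times\mathbb E^k$. Let $P_i$ be the
pull-back of a multiple of a point of the $i$-th factor; we take it so divisible
that the finitely many positive rational multiples of $P_i$ used to define
divisors below are very ample. Given rational numbers $g_i\in(0,1/z_0)$, let
\[
G\in\Big|\Gamma+\sum g_iP_i\Big|
\]
be a general divisor. As $h^0(\Gamma)>k$, it contains no fibre
$S\times\{\rm pt\}$. It therefore maps to $I$, and $h$ pulls back to
$\sum g_iP_i$.

Consider the $\PP^2$-bundle
$\PP(\mathcal O\oplus\mathcal O(\Lambda\Gamma)^{\oplus2})$ over $B$, with
tautological class $\xi$ and coordinates $y_0\in H^0(\xi)$ and
$y_1,y_2\in H^0(\xi-\Lambda\Gamma)$. Let $Z$ be its blow-up along the copy of $G$
inside the section $\{y_1=y_2=0\}$. We denote by $D$ the exceptional divisor, by
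$B_0\simeq B$ the strict transform of the section, and we set
\[
\eta=\xi+G-D .
\]
The classes $\xi$ and $\eta$ are free, and trivial on $B_0$. A class
$M+\beta\xi+z\eta$, with $M$ coming from $B$, is ample if $M$ is ample and
$\beta,z>0$. Moreover
\begin{equation}\label{eq:KZ}
K_Z+D=K_S+2\Lambda\Gamma+3G-3\eta .
\end{equation}
A neighbourhood of $B_0$ is the total space of
$\mathcal O(-\Lambda\Gamma-G)^{\oplus2}$, whose fibre coordinates we still call
$y=(y_1,y_2)$. For integers $\beta,z\ge0$, expansion in monomials gives
\begin{equation}\label{eq:sections}
H^0(Z,M+\beta\xi+z\eta)=\bigoplus_{|\alpha|\le\beta+z}
H^0\big(B,\,M+|\alpha|\Lambda\Gamma+\min(|\alpha|,z)G\big)\,y^\alpha ,
\end{equation}
and hence
\begin{equation}\label{eq:volume}
\frac{\vol(M+\beta\xi+z\eta)}{n!}=\int_0^{\beta+z}
x\,\frac{\vol_B(M+x\Lambda\Gamma+\min(x,z)G)}{(n-2)!}\,dx .
\end{equation}

For a parameter $b>z_0$ we define
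\begin{align*}
L_z&=\Theta+\sum P_i+b\xi-zD\\
&=(\Theta-z\Gamma)+\sum(1-zg_i)P_i+(b-z)\xi+z\eta .
\end{align*}
This class is ample for $0<z<z_0$ and nef for $z=z_0$. Our polarization will be
$L_a$, with $a$ slightly less than $z_0$, on a cover $X$ of $Z$ for which $K_X+D$
has the form
\begin{equation}\label{eq:chi}
\chi=\lambda\big(L_{z_0}-(b-b')\xi\big)+e,\qquad
e=2\Lambda\Gamma+e_S+\sum e_iP_i+e_\xi\xi+e_\eta\eta .
\end{equation}
Here $b'$ is a constant, $e_S\in\Pi_0$, and $|e_i|,|e_\xi|,|e_\eta|\le1$.

We divide all volumes and intersection numbers on $Z$ by
$\Lambda^2\Gamma^2(P_1\cdots P_k)/2$. For a number $\mu=(n-1)\lambda+m$ we
consider the polynomials
\[
V(z)=\frac{L_z^n}{n!},\quad p=-V',\quad
\Phi(z)=\frac{\chi\cdot L_z^{n-1}}{(n-1)!}-\mu V(z),\quad F(z)=\int_a^z\Phi .
\]
Thus $p(z)=D\cdot L_z^{n-1}/(n-1)!$, while $F(z)$ will be the Futaki invariant of
the deformation to the normal cone of $D$ with parameter $z-a$.

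\begin{prop}\label{prop:numbers}
One can fix $\Theta$ and $b'\in(z_0,3z_0)$ so that the following holds. For all
large $\nu$ there are rational $a,b,g_i,\mu$ and a rational class $\chi$ of the
form \eqref{eq:chi}, whose components along $S$, $\xi$ and $\eta$ are integral,
such that:
\begin{enumerate}
\item $F'(a)=p(a)$, $F(z_0)=F'(z_0)=0$, and $F>0$ on $(a,z_0)$;
\item $V(z_0)$ is irrational;
\item as $\nu\to\infty$, we have $b\to3z_0$, each $g_i$ has a limit in
$(0,1/z_0)$, and $V(z_0)$, $\nu^2(z_0-a)$ and $m/\nu^2$ have positive limits.
\end{enumerate}
\end{prop}

\begin{proof}
For a polynomial $\rho$ put
\[
V_\rho(z)=\Lambda^{-2}\Big(\rho(0)\int_z^bxQ(-\Lambda x)\,dx
+\int_0^zxQ(z-x-\Lambda x)\rho(z-x)\,dx\Big).
\]
By \eqref{eq:volume} we have $V=V_q$, where $q(u)=\prod(1-g_iu)$. As
$\nu\to\infty$, the polynomial $V_\rho$ tends to
\[
V^\infty_\rho(z)=\rho(0)\,b^4/4+\int_0^zx^3\big(\rho(z-x)-\rho(0)\big)\,dx .
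\]
From $L_{z_0}=L_z+(z-z_0)D$ we obtain
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi&=\lambda\big(V+(z-z_0)p-(b-b')\partial_bV\big)-mV+\Phi_e,\\
\Phi'&=\lambda(z-z_0)p'+mp+\Phi_e' .
\end{aligned}
\end{equation}
Here $\partial_bV=\xi\cdot L_z^{n-1}/(n-1)!$ does not depend on $z$, and tends to
$b^3$. The term $\Phi_e=e\cdot L_z^{n-1}/(n-1)!$ is, by \eqref{eq:volume}, a
polynomial in $z$, $b$, $g_i$, $1/\Lambda$ and the coordinates of
$e-2\Lambda\Gamma$. So it stays bounded, together with its derivatives in $z$,
$b$ and $g_i$. All these formulas make sense for real parameters.

A rational polynomial with a double root at $z_0$ has one at $z_1$ too. We must
therefore solve the five equations
\begin{equation}\label{eq:five}
F'(a)=p(a),\qquad F(z_0)=F'(z_0)=F(z_1)=F'(z_1)=0 .
\end{equation}

\emph{Step 1: choice of $\Theta$.} Put $p_\infty=-(V_q^\infty)'$. Then $p_\infty$
vanishes to order at least four at $0$, and $p_\infty'''=6(1-q)$. We look for $q$
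with $k$ distinct roots, all larger than $z_0$, such that
\begin{equation}\label{eq:far}
\int_{z_0}^{z_1}(z-z_0)^jp_\infty'(z)\,dz=0,\qquad j=1,2 .
\end{equation}
Suppose first that $(z_0,z_1)=(0,1)$. Let
$F_0=z^6(1-z)^2\prod_{i=2}^{k-2}(i-z)$ and take $p_\infty'=KF_0''/z$, with $K>0$.
Then \eqref{eq:far} holds. By Rolle's theorem $(F_0''/z)''$ has $k-1$ simple
positive roots and a simple root at $0$, where it is increasing. So for $K$ large
$q=1-\frac K6(F_0''/z)''$ has $k$ distinct positive roots. Moreover
\[
V_q^\infty(0)-V_q^\infty(1)=\int_0^1(1-z)p_\infty'\,dz
=2K\int_0^1\frac{F_0}{z^3}\,dz>0 .
\]
The equations \eqref{eq:far} are linear in the coefficients $q_1,q_2$ of $u,u^2$
in $q$. Their matrix is invertible, being up to scaling the Gram matrix of
$z^2,z^3$ on $[0,1]$. Hence we can fix $\Theta$, with $(z_0,z_1)$ close to $(0,1)$,
and a solution $q$ of \eqref{eq:far} which has $k$ distinct roots larger than
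$z_0$ and satisfies $V_q^\infty(z_0)\ne V_q^\infty(z_1)$.

Since $0<q<1$ on $(0,z_0]$, we have $p_\infty(z_0)>0$, $p_\infty'(z_0)>0$ and
$0<V_q^\infty(z_0)<b^4/4$. We define $b'$ by requiring that
\begin{equation}\label{eq:b}
V_q^\infty(z_0)=(b-b')\,b^3
\end{equation}
for $b=3z_0$. Then $9z_0/4<b'<3z_0$.

\emph{Step 2: a real solution.} For each $\nu$ choose $e_S,e_\xi,e_\eta$ so that
the components $\lambda N+2\Lambda\Gamma+e_S$, $\lambda(b'-z_0)+e_\xi$ and
$\lambda z_0+e_\eta$ of $\chi$ are integral, and let $e_i=0$. Write
$a=z_0-\gamma\nu^{-2}$ and $m=\hat m\nu^2$. Our unknowns are
$q_1,q_2,b,\gamma,\hat m$. The system \eqref{eq:five} is equivalent to
\begin{gather*}
\lambda^{-1}\int_{z_0}^{z_1}(z-z_0)^{j-1}\Phi'\,dz=0\quad(j=1,2),\qquad
\lambda^{-1}\Phi(z_0)=0,\\
-\int_a^{z_0}\Phi'\,dz=p(a),\qquad \nu^2\int_a^{z_0}(z-a)\Phi'\,dz=0 .
\end{gather*}
By \eqref{eq:Phi} these equations converge, locally in $C^1$, to \eqref{eq:far},
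\eqref{eq:b} and
\[
\tfrac12\gamma^2p_\infty'(z_0)-\gamma\hat m\,p_\infty(z_0)=p_\infty(z_0),\qquad
\tfrac16\gamma^3p_\infty'(z_0)=\tfrac12\gamma^2\hat m\,p_\infty(z_0).
\]
The last pair has the non-degenerate solution
$\gamma=(6p_\infty(z_0)/p_\infty'(z_0))^{1/2}$, $\hat m=2/\gamma$. The
$b$-derivative of the difference of the two sides of \eqref{eq:b} is
$-3(b-b')b^2\neq0$. So the Jacobian of the limit system is block triangular and
invertible, and for large $\nu$ there are real solutions of \eqref{eq:five}
satisfying (3).

For these solutions $F'''=\lambda(p_\infty'(z_0)+o(1))>0$ on $[a,z_0]$. By Hermite
interpolation $F(z)=(z-a)(z-z_0)^2F'''(z')/6$ for some $z'\in[a,z_0]$, so that
$F>0$ on $(a,z_0)$.

\emph{Step 3: a rational solution.} By varying $\mu$ and the $e_i$ we can add to
$\Phi$ any $V_\rho$ with $\deg\rho\le k$, because $q$ and the $q/(1-g_iu)$ span
the polynomials of this degree. We claim that \eqref{eq:five} has rank five in
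these variables when $\nu$ is large. If not, there is $\rho$ of degree at most
$4$ and of norm one such that $V_\rho$ vanishes at $a,z_0,z_1$ and has zero
integral on $[a,z_0]$ and on $[z_0,z_1]$. It then has five zeros in $[a,z_1]$.
Letting $\nu\to\infty$, we find a non-zero $V^\infty_\rho$ with five positive
zeros, counted with multiplicity. But it is a combination of
$1,z^5,z^6,z^7,z^8$, and this contradicts Descartes' rule of signs.

Now fix $\nu$ and move $a,b,g_i$ to nearby rational values. The conditions
$F'(a)=p(a)$ and $Q^2\mid F$ become a linear system over $\QQ$, of maximal rank,
for $\mu$ and the $P_i$-components of $\chi$. It has rational solutions close to
the real one. The inequalities $F'''>0$ and $V(z_0)\ne V(z_1)$ persist. The first
gives (1) as before, and the second gives (2) because $V\in\QQ[z]$.
\end{proof}

We can now define $X$. By \eqref{eq:KZ} we have $\chi-K_Z-D=R_B+R_\infty$, where
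$R_\infty$ is a positive integral combination of $\xi$ and $\eta$, and $R_B$ comes
from $B$. The $S$-component of $R_B$ is $\lambda N+e_S-K_S-3\Gamma$. By
\eqref{eq:theta} this is $K_S+4\Gamma$ plus an ample class. So it is very ample and
has no higher cohomology, by Kodaira vanishing and Castelnuovo--Mumford
regularity. The same then holds for $R_B$.

Choose general divisors $\Delta_B\in|2R_B|$ on $B$ and $\Delta\in|2R_\infty|$ on
$Z$. Note that $\Delta$ is disjoint from $B_0$. Let $Z'\to Z$ be the pull-back of
the double cover of $B$ branched along $\Delta_B$. Let $X\to Z'$ be the double
cover branched along $\Delta$, where as square root of $\mathcal O(\Delta)$ we take
$R_\infty$ twisted by a non-trivial $2$-torsion line bundle on $\mathbb E^k$. The
twist makes the preimage of $B_0$ connected. By Bertini's theorem $X$ is smooth.
We keep the names $D$ and $B_0$ for the preimages, which are smooth and connected,
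and we set
\[
L=L_a .
\]
Then $K_X+D\equiv\chi$, and both $\chi$ and $K_X\equiv\chi-\xi-G+\eta$ are ample.
The equation $\Phi(a)=p(a)$ says exactly that $\mu=nK_X\cdot L^{n-1}/L^n$.

We divide intersection numbers and weights on $X$, on its submanifolds and on its
test configurations by four times the constant used on $Z$. In this way $V$, $p$
and $\Phi$ keep their meaning.

\section{Sign of the Donaldson--Futaki invariant}

Fix a normal test configuration of $(X,L)$, with the notation of
\eqref{eq:filtration}, and put
\[
\Ent=\sum\sigma_jA_{(X,D)}(v_j).
\]
In this section $\nu$ is large. The letter $C$, and the constants implied by
$O(\cdot)$, depend only on $\theta$, $C_0$ and the numerical data fixed before
$\nu$; in particular they do not depend on the test configuration.

Let $Y\to X$ be the blow-up of $B_0$, with exceptional divisor
$E\simeq\PP^1\times B_0$. The pencil spanned by $y_1,y_2$ has class
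$\Sigma=\eta-\Lambda\Gamma-G$ on $X$, and $\Sigma-E$ is free on $Y$. If $M_z$ is the
$B$-component of $L_z$, then
\begin{equation}\label{eq:LxE}
L_z-xE=M_z+x(\Lambda\Gamma+G)+(b-z)\xi+(z-x)\eta+x(\Sigma-E).
\end{equation}
Fix a rational $\delta\in(0,z_0/2)$, independent of $\nu$. For $a\le z<z_0$ and
$0<x\le\delta$ the class \eqref{eq:LxE} is ample, and
\begin{equation}\label{eq:compare}
\Lambda x\,\Gamma\le L_z-xE,\qquad \Delta\le C\lambda\,(L_z-\delta E).
\end{equation}

As $z\to z_0$, no fixed multiple of $L_z$ dominates $\Gamma$, and so
Proposition \ref{prop:weights} does not bound $w^\Gamma$ in terms of $w$. The
following inequality is the substitute.

\begin{prop}\label{prop:hardy}
Let $z\in(a,z_0)$ be rational, and let $\cG$ be the filtration $\cF^{\ge z-a}$ of
$(X,L_z)$, taken along $D$ and shifted so that $\max\cG=0$. Then
\[
\Ent-2w^\Sigma(\cG)+\theta\,w^\Gamma(\cG)\ \ge\ C\nu\,w(\cG).
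\]
\end{prop}

\begin{proof}
We absorb the shift in the $\varphi_j$. Take for $\Sigma$ a general member of the
pencil, so that it is smooth and connected and $v_j(\Sigma)=v_j(E)$ for all $j$.
After a linear change of coordinates $\Sigma=\{y_1=0\}$. Put
$a_j=A_{(Y,D+E)}(v_j)\ge0$, so that $A_{(X,D)}(v_j)=a_j+2v_j(E)$. Since
$w(\cG|_\Sigma)\le0$, Proposition \ref{prop:bfj}(1) gives
\begin{equation}\label{eq:H}
\Ent-2w^\Sigma(\cG)\ \ge\ \mathcal H:=\sum\sigma_ja_j-w(\cG|_\Sigma)\ \ge\ 0 .
\end{equation}
Let $\cG^\eps$ be the filtration of $L_z+\eps\Delta$ given by Proposition
\ref{prop:bfj}(2). For the rest of this proof, slices and truncations are taken
along $E$. The equation of $\Delta$ trivializes $\mathcal O(\Delta)$ near $E$. So
all the $\cG^\eps_x$ are filtrations of $(E,L_z-xE)$, and $\cG^\eps_x\ge\cG_x$. Let
also $\cC_x$ be the slice of $\cG|_\Sigma$ along the divisor $B_0\subset\Sigma$. We
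claim that
\begin{equation}\label{eq:claim}
w(\cG^x_x)\ge x\,w(\cC_x).
\end{equation}

The group $GL_2$ acts on $Z'$ through the coordinates $y$, preserving $D$ and
$B_0$, and it acts on all our line bundles. Its Lie algebra therefore acts on
rational sections over $X$. Write the equation of $\Delta$ on $X$ as $\psi^2$. For
$\zeta\in\mathfrak{gl}_2$, the field $\psi\zeta$ is locally a regular vector field
on $Y$, tangent to $D+E$. Thus $\zeta$ raises the order of pole along $\{\psi=0\}$
by at most two, and does not lower the order along $D$. By Lemma
\ref{lem:derivative} it lowers $v_j$ by at most $a_j+v_j(\psi)$.

Let $l=rx$. For $|\alpha|=l$ the operator $y^\alpha\partial_{y_2}^l$ is a
polynomial of degree $l$ in the fields $y_i\partial_{y_{i'}}$, as one sees by
induction on $l$. So if $s\in H^0(X,rL_z)$, then
\[
s'=\psi^{2l}\,y^\alpha\partial_{y_2}^l\,s
\]
is a regular section of $r(L_z+x\Delta)$, and $\cG^x(s')\ge\cG(s)$. Since $X\to Z'$
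is \'etale near $B_0$, we can expand $s$ in a power series in $y$, with
coefficients on $B_0$. Suppose that $s|_\Sigma$ has leading term $u\,y_2^l$. Our
operator kills all monomials of degree less than $l$, and all those of degree $l$
other than $y_2^l$. Hence $s'$ has leading term $l!\,u\,y^\alpha$. This shows that
$\cG^x_x(uy^\alpha)\ge\cC_x(u)$ for every $u$ and for each of the $l+1$ monomials
$y^\alpha$. Summing over a basis adapted to $\cC_x$, we get \eqref{eq:claim}.

Now let $0<\eps\le x$ be rational. If $s$ and $s'$ have degrees $r$ and $r'$ with
$r'x=(r+r')\eps$, then $\cG^\eps(ss')\ge\cG(s)+\cG^x(s')$. By \eqref{eq:concave}
and \eqref{eq:claim},
\[
w(\cG_x^\eps)-w(\cG_x)\ \ge\ \frac\eps x\big(w(\cG^x_x)-w(\cG_x)\big)
\ \ge\ \eps\Big(w(\cC_x)-\frac{w(\cG_x)}x\Big).
\]
The function $w(\cG_x)/x$ is bounded, because the volume of $(L_z-xE)|_E$ vanishes
at $x=0$. We integrate over $[\eps,\delta]$, and use $\cG^\eps_x\geq\cG_x$ on
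$(0,\eps)$. By Propositions \ref{prop:slices}, \ref{prop:bfj}(2) and
\ref{prop:weights}(6),
\begin{align*}
\eps\int_\eps^\delta\Big(w(\cC_x)-\frac{w(\cG_x)}x\Big)dx
&\le w(\cG^\eps)-w(\cG)-w\big((\cG^\eps)^{\ge\delta}\big)+w(\cG^{\ge\delta})\\
&\le\eps\Big(\sum\sigma_ja_j+w^\Delta(\cG)-w^\Delta(\cG^{\ge\delta})\Big)+o(\eps).
\end{align*}
All weights of $\cG$ are non-positive. Hence $w^\Delta(\cG)\le0$,
$w(\cG^{\ge\delta})\ge w(\cG)$ and $\int_0^\delta w(\cC_x)\,dx\ge w(\cG|_\Sigma)$.
Moreover $w^\Delta(\cG^{\ge\delta})\ge C\lambda\,w(\cG)$, by \eqref{eq:compare} and
Proposition \ref{prop:weights}(3),(4). Letting $\eps\to0$ we obtain
\[
\int_0^\delta\frac{w(\cG_x)}x\,dx\ \ge\ -\mathcal H+C\lambda\,w(\cG).
\]

Finally we apply Proposition \ref{prop:slices} to $|\Gamma|$; the connectedness
hypotheses hold because $X$ and $E$ have connected fibres over $S$. Using the
first inequality in \eqref{eq:compare}, we get
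\[
w^\Gamma(\cG)\ \ge\ \frac n{\Lambda\delta}\,w(\cG)
+\frac n\Lambda\int_0^\delta\frac{w(\cG_x)}x\,dx
\ \ge\ -\frac n\Lambda\,\mathcal H+C\frac\lambda\Lambda\,w(\cG).
\]
Since $\lambda/\Lambda=\nu$ and $n\theta\le\Lambda$, the statement follows from
\eqref{eq:H}.
\end{proof}

The error here is of order $\nu$, whereas $m$ is of order $\nu^2$. This margin
gives the following.

\begin{prop}\label{prop:bulk}
In the situation of Proposition \ref{prop:hardy}, if $z$ is close enough to $z_0$
then
\[
\Ent+w^\chi(\cG)-\mu\,w(\cG)\ \ge\ -w(\cG).
\]
\end{prop}

\begin{proof}
We have $-D\le\eta$ and $P_i,\xi,\eta\le CL_z$. So for $\lambda(z_0-z)\le1$,
formulas \eqref{eq:chi} and \eqref{eq:theta} give
\[
\chi\le\lambda\big(L_z-(b-b')\xi\big)-2\Sigma+\theta\Gamma+CL_z .
\]
Put $A=L_z-(V(z)/\partial_bV)\,\xi$, so that $nA\cdot L_z^{n-1}=(n-1)L_z^n$. Then
\[
\lambda\big(L_z-(b-b')\xi\big)=(\lambda-m_z)A+m_zL_z,\qquad
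m_z=\lambda\,\frac{V(z)-(b-b')\partial_bV}{V(z)} .
\]
By \eqref{eq:Phi}, the equation $\Phi(z_0)=0$ gives $m_z=m+O(1)$ for $z$ close to
$z_0$. In particular $0<m_z<\lambda$, and $V(z)/\partial_bV$ is close to $b-b'$. As
$b'>z_0$, the class $A$ is ample. By Propositions \ref{prop:weights}(3)--(5) and
\ref{prop:hardy},
\begin{align*}
\Ent+w^\chi(\cG)-\mu\,w(\cG)
&\ge\Big((n-1)(\lambda-m_z)+\big(n-\tfrac1n\big)m_z-\mu+C\nu\Big)w(\cG)\\
&=\Big(-\frac mn+O(\nu)\Big)w(\cG).
\end{align*}
Since $w(\cG)\le0$ and $m/\nu\to\infty$, we are done.
\end{proof}

\begin{prop}\label{prop:stable}
The polarized manifold $(X,L)$ is $K$-stable.
\end{prop}

\begin{proof}
We now slice along $D$. For $z\in(a,z_0)$ let
\[
f(z)=\max\cF_{z-a},\qquad J(z)=p(z)f(z)-w(\cF_{z-a})\ge0,
\]
extended from rational $z$ by Proposition \ref{prop:slices}. The function $f$ is
bounded and concave. Multiplying high powers of a section which does not vanish
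on $D$ by a fixed section which does, we see that $\max\cF|_D\le f(a^+)$. Since
$K_X\equiv\chi-D$, formula \eqref{eq:mab} and Proposition \ref{prop:bfj}(1), with
$c=0$, give
\begin{equation}\label{eq:start}
\Mab(\cX,\cL)\ge\Ent+w^\chi(\cF)-\mu\,w(\cF)-p(a)f(a^+).
\end{equation}

The divisor $D$ maps to $G$, and hence to $I$. So by \eqref{eq:incidence} we have
$\Gamma\le C_0(N+\sum g_iP_i)\le CL_z$ on $D$. We also have
$L_{z_0}\le L_z+(z_0-z)\eta\le(z_0/z)L_z$. It follows that $\chi\le\lambda'L_z$ on
$D$, with $\lambda'=\lambda+O(\nu^3)$. For large $\nu$ we have
$\mu-\lambda'(n-1-\frac1{n-1})\ge1$. We apply Proposition
\ref{prop:weights}(3),(4) to $\cF_{z-a}-f(z)$ and shift back. The result is
\[
w^\chi(\cF_{z-a})-\mu\,w(\cF_{z-a})\ \ge\ J(z)-\Phi'(z)f(z).
\]
Write $\cG_z$ for the filtration of Proposition \ref{prop:hardy}. Combining the
last inequality with \eqref{eq:start}, Proposition \ref{prop:slices} (for a very
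ample multiple of $\chi$) and Proposition \ref{prop:bulk}, we get
\[
\Mab(\cX,\cL)\ge-w(\cG_z)+\Phi(z)\max\cF^{\ge z-a}
+\int_a^z(J-F''f)-F'(a)f(a^+).
\]
Let $z\to z_0$. The second term tends to zero. We integrate by parts twice, using
$F(a)=F(z_0)=F'(z_0)=0$; the boundary terms $Ff'$ vanish because $f$ is bounded
and concave. We find
\begin{equation}\label{eq:final}
\Mab(\cX,\cL)\ \ge\ \limsup_{z\to z_0}\big(-w(\cG_z)\big)+\int_a^{z_0}J\,dz
+\int_a^{z_0}F\,d(-f') .
\end{equation}
The three terms are non-negative, so $(X,L)$ is $K$-semistable.

Suppose that $\DF(\cX,\cL)=0$, so that all three vanish. Take a flag starting with
$D$. The vanishing of the first term says that $\hat\cF$ is constant on
$\{\alpha_1>z_0-a\}$. That of the second says that $\hat\cF=f(a+\alpha_1)$ on
$\{\alpha_1<z_0-a\}$, and that of the third says that $f$ is affine.

If $f$ is not constant, the Duistermaat--Heckman measure of the test configuration
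therefore has an atom of irrational mass $V(z_0)/V(a)$. This is impossible: its
atoms come from the components of the central fibre on which $\CC^*$ acts
trivially, and their masses are the normalized degrees of these components
\cite[\S5]{BHJ}. Hence $\hat\cF$ is constant. A normal test configuration whose
Duistermaat--Heckman measure is a Dirac mass is trivial \cite[Corollary B]{BHJ}.
\end{proof}

We turn to the other side of the alternative.

\begin{prop}\label{prop:unstable}
Suppose that $S,G,\Delta_B,\Delta$ are deformed in such a way that the varieties
above remain smooth, and that $\Gamma$, $\Theta-a\Gamma$ and the $S$-component
$\chi_S$ of $\chi$ remain ample. If $N$ is not nef on the new surface, then the
new $(X,L)$ is $K$-unstable.
\end{prop}

\begin{proof}
The intersection numbers, and so $\Phi$ and $F$, are unchanged, but they no longer
compute volumes. For $a\le z<z_0$ let
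\[
\Phi^*(z)=(\nabla_\chi-\mu)\vol(L_z)/n!,
\]
where $\nabla_\chi$ is the derivative in the direction $\chi$. For a big class $M$
on $S$ put $\ex(M)=\vol(M)-M^2$. If $\Neg(M)$ is the negative part of the Zariski
decomposition, then $\ex(M)=-\Neg(M)^2$. This is zero if $M$ is nef and positive
otherwise. Moreover $\nabla_{\chi_S}\ex(M)=-2\chi_S\cdot\Neg(M)\le0$.

The classes $\Theta-u\Gamma$ with $u<z_0$ are big, having positive square and
positive degree. Consider a class close to $L_z$, with $B$-component
$M+\sum\ell_iP_i$. By \eqref{eq:volume}, its volume exceeds its self-intersection
by a positive constant times
\[
\int_0^{z_0-a}x\,\ex\big(M+(\Lambda+1)x\Gamma\big)\prod(\ell_i+xg_i)\,dx ;
\]
indeed for larger $x$ the relevant class on $S$ is ample. At $L_z$, the
logarithmic derivative of the product in the direction $\chi$ is at most
$k\lambda+C<\mu$. Hence $\Phi^*\le\Phi$, with strict inequality whenever
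$\Theta-z\Gamma$ is not nef. This is the case for all $z$ close to $z_0$. Since
$F(z_0)=0$, we can fix a rational $z<z_0$ with $\int_a^z\Phi^*<0$. Put $c=z-a$.

Let $\cX$ be the blow-up of $X\times\PP^1$ along $D\times\{0\}$, with exceptional
divisor $\cE$, and let $\cL=L-c\cE+(c+1)\cX_0$. Then $K^{\log}=K_X+\cE$. Counting
sections, for small $\eps\ge0$ we get
\[
\frac{\vol(\cL+\eps K^{\log})}{n+1}=\vol(L+\eps K_X)
+\int_0^c\vol\big(L+\eps K_X-\max(u-\eps,0)D\big)\,du .
\]
Therefore
\begin{equation}\label{eq:negative}
(\nabla_{K^{\log}}-\mu)\,\frac{\vol(\cL)}{(n+1)!}=\int_a^z\Phi^*<0 .
\end{equation}

It remains to replace $\cL$ by a nef bundle. The divisor
$\Neg_u=\Neg(\Theta-z\Gamma+u\Gamma)$ is piecewise affine in $u\in[0,c]$, with
rational breakpoints $0=u_0<\dots<u_l=c$ \cite{BKS}, and $\Neg_c=0$. On
$Y\times\PP^1$ consider the effective $\QQ$-divisors
\[
\cD(x',x)=x'\{\tau=0\}+(c-x')D+xE+\Neg_u,\qquad u=x'+(\Lambda+1)x\le c,
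\]
where $x,x'\ge0$. They are all convex combinations of the finitely many divisors
$\cD(u_j,0)$ and $\cD(0,u_j/(\Lambda+1))$. For each of the latter, the class
$L+(c+1)\{\tau=0\}-\cD$ is nef by \eqref{eq:LxE}.

Let $\mathfrak a$ be the sum of the ideals of $X\times\PP^1$ defined by $r$ times
these finitely many divisors. It contains $\tau^{rc}$. Let $\cX'\to\cX$ be a smooth
equivariant model, isomorphic to $\cX$ away from the central fibre, on which
$\mathfrak a$ becomes invertible, say equal to $\mathcal O(-r\mathcal N)$. Put
$\cP=L+(c+1)\cX_0-\mathcal N$. After a further pull-back, $r\cP$ is a quotient of a
direct sum of nef line bundles, so $\cP$ is nef. Also $\cL-\cP$ is effective,
because $\mathfrak a\subset(\tau,\mathcal O(-D))^{rc}$.

We claim that $\vol(\cP)=\vol(\cL)$. All the data come from $Z\times\PP^1$, so we
may check this there. By \eqref{eq:sections}, the sections of $r\cL$ are spanned by
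monomials $\tau^{rx'}s_\alpha y^\alpha$, which vanish to order at least $r(c-x')$
along $D$. Let $|\alpha|=rx$ and $u=x'+(\Lambda+1)x$. If $u\le c$, the
$S$-component of the class of $s_\alpha$ is $r(\Theta-z\Gamma+u\Gamma)$, so the
monomial vanishes on $r\cD(x',x)$. If $u>c$, it vanishes on one of the divisors
$r\cD$ with $u=c$. In both cases it is a section of $r\cP$, and the claim follows.

For any class $A$ we have $\vol(\cP+\eps A)\le\vol(\cL+\eps A)$, with equality at
$\eps=0$. So the volume has the same differential at $\cP$ and at $\cL$. This
differential vanishes on the divisors contracted by $\cX'\to\cX$, and the two log
canonical classes differ by a combination of such divisors. Thus
\eqref{eq:negative} says that $\Mab(\cX',\cP)<0$, where $\Mab$ is defined by the
intersection numbers in \eqref{eq:mab}. As in \cite{ADL}, we perturb the big and
nef bundle $\cP$ to a relatively ample one by adding a small multiple of a
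relatively ample extension of $L$ and rescaling. The sign is preserved, and so
$(X,L)$ is $K$-unstable.
\end{proof}

\section{Applications}

In order to apply these results we need a suitable family of surfaces. Let
$\mathcal U\subset\CC^{12}$ be the space of ordered sets of ten points of $\PP^2$,
no three collinear, the first four being the standard frame. Let $S_t$ be the
blow-up at $t\in\mathcal U$, and let $K$ be its canonical class. The Weyl group is
generated by the permutations of the $E_i$ and by the reflection in
$H-E_1-E_2-E_3$. Each of its elements $\sw$ induces a birational self-map $\cre$ of
$\mathcal U$. For very general $t$, the points $\cre(t)$ are obtained by
contracting the curves of classes $\sw E_1,\dots,\sw E_{10}$ on $S_t$
\cite[Chapter VI]{DO}.

Let $C_i=-K+E_i$, so that the class of Theorem \ref{thm:cremona} is
$A=C_9+2C_{10}$, and $A^2=4$. For very general $t$ the class $A$ is ample. Indeed
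$C_9$ and $C_{10}$ are then smooth cubics with $C_i^2=0$ and $C_9\cdot C_{10}=1$. A
curve orthogonal to both restricts trivially to $C_{10}$, so by generality its
class is a multiple of $E_{10}$; but $A\cdot E_{10}=1$.

Put $\alpha_0=E_1-E_2$ and $\alpha_1=2A+3\alpha_0$. Quadratic transformations at the
three largest multiplicities take $\alpha_1$, through the degrees
$18,15,12,8,7,5,4,2,1$, to the class of a line through three points. So the
reflections in $\alpha_0$ and $\alpha_1$ lie in the Weyl group. Their product
$\sw=s_{\alpha_1}s_{\alpha_0}$ satisfies $\sw A=17A+24\alpha_0$ and
$\sw\alpha_0=12A+17\alpha_0$. With $N=A+\sqrt2\,\alpha_0$ and $\rho=17+12\sqrt2$ we
get $N^2=0$ and
\begin{equation}\label{eq:axis}
\sw^jA=\rho^{-j}A+\tfrac12(\rho^j-\rho^{-j})N .
\end{equation}
From now on $\cre$ is the map induced by this $\sw$. Let
$\mathcal B\subset\mathcal U$ be the set where some $\sw^jA$, $j\ge0$, is not ample.
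It is a countable union of proper subvarieties. By \eqref{eq:axis}, if $A$ is ample
on $S_t$, then $N$ is nef on $S_t$ if and only if $t\notin\mathcal B$.

We shall show that $\mathcal B$ accumulates at points outside $\mathcal B$, by means
of Montel's theorem. Let $f$ be the cross-ratio of the lines $p_1p_i$, $3\le i\le6$,
normalized so as to vanish when the first two coincide, and let $f_j=f\circ\cre^j$.

\begin{lem}\label{lem:omit}
If $\sw^jA$ is ample on $S_t$, then $f_j$ is regular at $t$ and
$f_j(t)\ne0,1,\infty$.
\end{lem}

\begin{proof}
Denote images under $\sw^j$ by a prime. The classes $E_i'$ and $C_{10}'$ are
effective by Riemann--Roch. Both $E_{10}'$ and $C_{10}'$ have degree one with respect
to $A'$, so they are integral curves. Contracting the $(-1)$-curve $E'_{10}$, we get
a surface with $K^2=0$ on which $-K=C_{10}'$ is nef. Its negative curves are $(-1)$-
and $(-2)$-curves.

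On a $(-2)$-curve the degree of $E_9'$ equals that of $A'$, and is positive. So a
component $R$ of $E_9'$ with $R\cdot E_9'<0$ is a $(-1)$-curve. The class $E_9'-R$ is
orthogonal to $K$ and has non-negative square. By the Hodge index theorem it is a
multiple of $K$, and $R\cdot E_9'=-1$. Intersecting with $E_9'$ we get $E_9'=R$.

Contract this curve too. Now $-K$ is nef and $K^2=1$. There are no $(-2)$-curves,
since their pull-backs would be orthogonal to $A'$. So we have a del Pezzo surface.
On it $E_1',\dots,E_8'$ are disjoint $(-1)$-curves, which $|H'|$ contracts to points
of $\PP^2$, no three collinear. Ampleness of $A'$ is Zariski open, so this
construction can be done in families near $t$. For very general parameters it gives
the first eight points of $\cre^j(t)$, and the lemma follows.
\end{proof}

Consider the space of sequences of ten successive point blow-ups of $\PP^2$, and its
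open part lying over the GIT-stable locus of $(\PP^2)^{10}$. Let $\cM$ be the
quotient of this part by $PGL_3$. As $10$ is prime to $3$, it is a smooth projective
compactification of $\mathcal U$. It is obtained from the GIT quotient by extracting
one divisor over each diagonal. The following fact is classical (compare
\cite[Chapter VI]{DO}).

\begin{lem}\label{lem:pseudo}
The map $\cre$ is an isomorphism of $\cM$ in codimension one.
\end{lem}

\begin{proof}
It suffices to check that each generator permutes the prime divisors of $\cM$, seen
as valuations. This is clear for permutations. For the quadratic transformation,
write $p_4,\dots,p_{10}$ in the basis $p_1,p_2,p_3$. This gives a $3\times7$ matrix
up to scaling of rows and columns, that is, a point of a $12$-dimensional torus
$\mathbb T$. The transformation is the inversion of $\mathbb T$.

Besides the prime divisors of $\mathbb T$, those of $\cM$ are of two kinds. First, for
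$i\le3<l$, the point $p_l$ may lie on the side opposite to $p_i$, or be infinitely
near to $p_i$. These are the toric valuations along which the $(i,l)$ entry tends to
$0$ and to $\infty$, and they are exchanged. Second, $p_1,p_2,p_3$ may be collinear,
two of them may be infinitely near, or two of the other points may be infinitely
near. These are the exceptional divisors of the blow-ups of $\mathbb T$ along the
subtori where, respectively, the matrix has rank one, two rows are proportional, or
two columns are proportional. Inversion preserves each of them.
\end{proof}

Let $\Omega_j=f_j^*\omega_{FS}$. It is a closed positive $(1,1)$-current on $\cM$,
cohomologous to a general fibre of $f_j$. Let $d_j$ be its mass with respect to a
fixed ample class.

\begin{lem}\label{lem:growth}
We have $\liminf_j\rho^{-2j}d_j>0$.
\end{lem}

\begin{proof}
Let $\beta=H-E_1-E_3-E_4$. Since $\beta\cdot A=0$ and $\beta\cdot\alpha_0=1$, we have
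$\sw^j\beta=\beta+\frac12(\alpha_0-\sw^j\alpha_0)$. So $b_j=|\sw^j\beta\cdot E_{10}|$
grows like $\rho^j$.

Fix nine very general points on a smooth cubic, and let $p_{10}$ move on it. Quadratic
transformations centred on the cubic map it isomorphically to a cubic. Hence $\cre^j$
of this configuration consists of the points given by the restrictions of the classes
$\sw^jE_i$, on the cubic embedded by the restriction of $\sw^jH$. There are $b_j^2$
positions of $p_{10}$ for which $\sw^j\beta$ restricts trivially. At each of them the
kernel of the restriction has rank one. So the new points are distinct, the only
collinear triple is $(1,3,4)$, and $f_j=0$.

Thus $f_j$ has degree at least $b_j^2$ on a fixed curve in $(\PP^2)^{10}$. This degree
is bounded by a constant times $d_j$, because the map from $(\PP^2)^{10}$ to $\cM$ is
a fixed dominant rational map.
\end{proof}

We are now ready to prove the theorems stated in the introduction.

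\begin{proof}[Proof of Theorem \ref{thm:cremona}]
By Lemma \ref{lem:pseudo}, $\cre^*$ acts continuously on closed positive
$(1,1)$-currents and linearly on their classes, and $\cre^*\Omega_j=\Omega_{j+1}$. So
$d(s)=\sum d_js^j$ is a rational function. By Lemma \ref{lem:growth} its radius of
convergence $s_0$ lies in $(0,1)$, and $s_0$ is a pole because $d_j>0$. Let $\Omega$
be a limit, as $s\uparrow s_0$, of the currents of mass one
\[
\Omega(s)=d(s)^{-1}\sum_{j\geq0} s^j\Omega_j .
\]
Then $s_0\,\cre^*\Omega=\Omega$.

As for Sibony's Green currents \cite{Si}, this relation prevents $\Omega$ from
charging a divisor $R$. Indeed, its generic Lelong number along the prime divisor
$\cre^j(R)$ is $s_0^{-j}$ times that along $R$, whereas Lelong numbers are bounded in
terms of the mass. By Siu's decomposition and the support theorem, $\Omega$ gives no
mass to any proper subvariety. So, for some coordinate $t_l$ of $\CC^{12}$, the
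coefficient $\Omega_{l\bar l}$ is a non-zero measure on $\mathcal U$ which does not
charge $\mathcal B$.

We claim that $\Omega_{l\bar l}$-almost every point is a limit of points of
$\mathcal B$ on the line through it in the direction $t_l$. If not, there are a disc
$\mathbb D$ and a Borel set $\mathcal V\subset\CC^{11}$ such that
$2\mathbb D\times\mathcal V\subset\mathcal U\setminus\mathcal B$ and
$\Omega_{l\bar l}(\mathbb D\times\mathcal V)>0$. On each disc $2\mathbb D\times\{y\}$,
$y\in\mathcal V$, all the $f_j$ omit three values by Lemma \ref{lem:omit}. By Montel's
theorem their spherical derivatives on $\mathbb D\times\{y\}$ are uniformly bounded.
The slices of $\Omega(s)$ on these discs therefore have mass $O(1/d(s))$, which tends
to zero. Along a subsequence, local potentials of $\Omega(s)$ converge in $L^1$ on
almost every line. So the slice of $\Omega$ on $\mathbb D\times\{y\}$ vanishes for
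almost every $y\in\mathcal V$. But $\Omega_{l\bar l}$ is the integral of the slices, a
contradiction.

We can thus choose a point outside $\mathcal B$ which is a limit of points of
$\mathcal B$ along a line. We take it as the origin of this line, and restrict to the
Zariski open set where $A$ is ample. The line meets $\mathcal B$ in a countable set,
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Carry out the construction of Section 3 on $S_0$. The line bundles defining $G$ and
$\Delta_B$ have no higher cohomology, and $\xi$, $\eta$ are relatively free. So, after
shrinking $U$, the general divisors $G$, $\Delta_B$, $\Delta$ can be chosen in
families. We get a family $(X_t,L_t)$, and we replace $L_t$ by an integral multiple.

Smoothness and transversality are Zariski open conditions. So are the very ampleness
of $\Gamma$, the conditions \eqref{eq:theta} and \eqref{eq:incidence}, and the
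ampleness of $\Theta-a\Gamma$, $\chi_S$ and $K_{X_t}$. We shrink $U$ so that they all
hold everywhere. The numerical data do not depend on $t$. Hence, if $N$ is nef on
$S_t$, the proof of Proposition \ref{prop:stable} applies to $X_t$ with the same
constants. If not, Proposition \ref{prop:unstable} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:nef} to the family of Theorem \ref{thm:cremona}, with the two
line bundles $A$ and $E_1-E_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unbounded}]
For (1) we use a standard constructibility argument (compare \cite{Od}). By
Gotzmann's regularity theorem, the Donaldson--Futaki invariant of a one-parameter
subgroup of $GL(H^0(X_t,rL_t))$ is a fixed linear combination of its Hilbert--Mumford
weights on finitely many Hilbert points of $X_t$. For diagonal subgroups, these
weights depend on $X_t$ only through the set of non-zero Pl\"ucker coordinates. So the
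pairs consisting of a point $t$ and a basis in which some diagonal subgroup
destabilizes form a constructible set. Its image in $U$ is constructible and
countable, hence finite.

For (2), let $\mathrm{Ca}(t)$ be the infimum, over K\"ahler metrics in $c_1(L_t)$, of
the $L^2$ norm of the scalar curvature minus its mean, normalized as in \cite{Do2}.
Donaldson's inequality gives $0<\Psi(X_{t_j},L_{t_j})\le\mathrm{Ca}(t_j)$. Hisamoto
\cite{Hi} proved Donaldson's conjecture that $\mathrm{Ca}=\max(\Psi,0)$, and so
$\mathrm{Ca}(0)=0$. Finally $\mathrm{Ca}$ is upper semicontinuous, because a positively
curved metric on $L_0$ extends to the nearby fibres. Hence $\mathrm{Ca}(t_j)\to0$.
\end{proof}

\end{document}
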